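\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb,enumerate,esint}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title{Wiener criterion for fractional Laplacians of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Wiener criterion for $(-\Delta)^s$ in the full range $0<s<n/2$. The Wiener condition is always necessary for regularity. It is sufficient for all $s$ if and only if $n\le7$, and in high dimensions it ceases to be sufficient at the order $s=1+(\log2+o(1))/\log n$, far outside the range of weighted positivity. We also construct Lipschitz domains with unbounded solutions, for the bilaplacian in every dimension $n\ge9$.
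\end{abstract}

\maketitle

\section{Introduction}

Wiener \cite{Wie} characterized the regular boundary points for the Laplacian by the divergence of a series of capacities. His theorem was carried over to measurable coefficients by Littman--Stampacchia--Weinberger \cite{LSW}, and the quasilinear theory was completed by Kilpel\"ainen--Mal\'y \cite{KM}. For nonlocal operators of order $2s<2$, it was proved by Bj\"orn \cite{Bjo} for the fractional Laplacian, and by Kim--Lee--Lee \cite{KLL1,KLL2} under $p$-growth and Orlicz growth. All of these proofs use the maximum principle, which is lost when $s>1$.

The known substitute is the \emph{weighted positivity} of Maz'ya, that is, the positivity of $\int\Phi\,u\,(-\Delta)^su$, where $\Phi$ is the fundamental solution. For integers $s=m\ge2$ and $n>2m$, it yields the Wiener criterion when $n\le2m+2$ or $(m,n)=(2,7)$; see Maz'ya \cite{Maz1,Maz2}. Recently, Li \cite{Li} disproved the criterion for $m=2$, $n\ge9$ and for $m\ge3$, $n\ge2m+3$. Much less is known for non-integer $s>1$. Eilertsen \cite{Eil} proved the sufficiency part for $s\ge n/2-1$, and showed that weighted positivity fails on a subinterval of $(1,n/2-1)$ when $n\ge8$. To our knowledge, the necessity part has been open for every non-integer $s>1$, and the sufficiency part for every non-integer $s\in(1,n/2-1)$. The aim of this paper is to find out how far the nonlocal Wiener criterion extends beyond $s=1$.

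Let $0<s<n/2$ and let $\Omega\subset\R^n$ be open and bounded. We denote by $\dot H^s$ the completion of $C_c^\infty(\R^n)$ in the norm $\|(-\Delta)^{s/2}u\|_{L^2}$, and by $H^s_0(\Omega)$ the closure of $C_c^\infty(\Omega)$ in $\dot H^s$. For $f\in C_c^\infty(\R^n)$, let $u_f$ be the solution of
\begin{equation*}
(-\Delta)^su_f=f\quad\text{in }\Omega,\qquad u_f\in H^s_0(\Omega).
\end{equation*}

\begin{definition}
A point $x_0\in\partial\Omega$ is \emph{regular} if $u_f(x)\to0$ as $\Omega\ni x\to x_0$ for every $f\in C_c^\infty(\Omega)$. The \emph{capacity} of a compact set $K$ is
\[
\capa(K)=\inf\{\|\phi\|_{\dot H^s}^2:\phi\in C_c^\infty(\R^n),\ \phi=1\text{ near }K\}.
\]
We say that \emph{the Wiener criterion holds} for $(n,s)$ if, for all $\Omega$ and $x_0\in\partial\Omega$, regularity is equivalent to
\begin{equation}\label{eq-Wiener}
\int_0^1\frac{\capa(\overline{B_\rho(x_0)}\setminus\Omega)}{\rho^{n-2s}}\frac{d\rho}{\rho}=\infty.
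\end{equation}
\end{definition}

Our first main result identifies the critical dimension and, asymptotically, the critical orders.

\begin{theorem}[Range of the Wiener criterion]\label{thm-range}\leavevmode
\begin{enumerate}[(i)]
\item The Wiener criterion holds for all $s\in(0,n/2)$ if and only if $n\le7$.
\item Let $\delta>0$ and $n\ge n_0(\delta)$. The Wiener criterion holds if
\[
s\le1+\frac{\log2-\delta}{\log n}\qquad\text{or}\qquad s\ge\frac n2-1,
\]
and it fails if
\[
1+\frac{\log2+\delta}{\log n}\le s\le\frac n2-1-\frac2n.
\]
\end{enumerate}
\end{theorem}

This follows from the next two theorems. With $\psi=\Gamma'/\Gamma$, we set
\[
\mathfrak d(n,s)=\psi(\tfrac n2)+\psi(1)-\psi(s)-\psi(\tfrac n2-s),\qquad
\kappa(n,s)=\frac{\Gamma(s)\,\Gamma(\frac n2+s-1)}{\Gamma(\frac n2)\,\Gamma(2s-1)}.
\]

\begin{theorem}[Wiener criterion]\label{thm-Wiener}
For every $s\in(0,n/2)$, a regular boundary point satisfies \eqref{eq-Wiener}. Conversely, assume that either
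\begin{enumerate}[(a)]
\item $\mathfrak d(n,s)>0$, or
\item $0<(s-1)\log n\le\vartheta<\log2$ and $n\ge n_0(\vartheta)$.
\end{enumerate}
Then \eqref{eq-Wiener} implies that $x_0$ is regular. More precisely,
\begin{equation}\label{eq-decay}
|u_f(x)|\le C\exp\bigg(-c\int_{|x-x_0|}^1\frac{\capa(\overline{B_\rho(x_0)}\setminus\Omega)}{\rho^{n-2s}}\frac{d\rho}{\rho}\bigg)
\end{equation}
for all $f\in C_c^\infty(\R^n)$ and $x\in\Omega\cap B_1(x_0)$, where $c=c(n,s)>0$ and $C=C(n,s,f)$.
\end{theorem}

\begin{theorem}[Failure of sufficiency]\label{thm-failure}
Let $1<s<n/2$ and $\kappa(n,s)\ge2$. Then some bounded domain $\Omega$ has an irregular boundary point satisfying \eqref{eq-Wiener}. If $\kappa(n,s)>2$, then $u_f$ is unbounded near this point for some $f\in C_c^\infty(\Omega)$.
\end{theorem}

For integer $s$ with $\kappa(n,s)>2$, this is the theorem of Li \cite{Li}. Our proof starts, as that of \cite{Li} does, from a compact set whose capacitary potential exceeds $2$ at a point.

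Let us turn to Lipschitz domains. By \cite{Maz1}, solutions of the biharmonic Dirichlet problem in such domains are continuous up to the boundary when $n\le7$. For $n\ge8$, the estimates of Shen \cite{She} fall short of boundedness; see also the survey \cite{BM}. Our second main result shows that boundedness is false.

\begin{theorem}[Lipschitz domains]\label{thm-Lipschitz}
Let $1<s<(n-1)/2$ and $\kappa(n-1,s)\ge2$. There exist a bounded Lipschitz domain $\Omega\subset\R^n$ with $0\in\partial\Omega$, a function $0\le f\in C_c^\infty(\Omega)$, and $\beta>0$ such that
\[
\fint_{B_r}|u_f|\,dx\ge r^{-\beta}\quad\text{for all small }r>0.
\]
This applies to $\Delta^2$ when $n\ge9$, and to $(-\Delta)^m$, $m\ge3$, when $n\ge2m+4$.
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}[(i)]
\item Weighted positivity fails when $\mathfrak d(n,s)<0$, by \eqref{eq-identity} and \eqref{eq-origin} below. For $s\in(1,2)$, this happens as soon as $s\ge1+C/n$. Case (b) therefore gives a Wiener criterion where neither the maximum principle nor weighted positivity is available. We replace the latter by the weaker estimate \eqref{eq-weighted}, and derive it from Kato's inequality.
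\item Theorem \ref{thm-Lipschitz} rules out the bound $C|x-y|^{2s-n}$ for the Green function of a Lipschitz domain, even if $C$ depends on the domain.
\item For a fixed $n\ge8$, the orders covered by neither Theorem \ref{thm-Wiener} nor Theorem \ref{thm-failure} remain undecided as regards sufficiency. We conjecture that the criterion holds whenever $s>1$ and $\kappa(n,s)<2$. Theorem \ref{thm-range} (ii) confirms this only asymptotically.
\end{enumerate}
\end{remark}

Section \ref{sec-prelim} develops a recursion that follows a solution from one scale to the next. The weighted estimates are proved in Section \ref{sec-weighted}, and sets with large capacitary potentials are constructed in Section \ref{sec-potential}. The main theorems are proved in Section \ref{sec-Wiener}. Appendix \ref{sec-gamma} contains the facts on the Gamma function that we use.

\section{Preliminaries}\label{sec-prelim}

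We write $b=n/2-s$ and $N=\lfloor s\rfloor+1$. Unless stated otherwise, constants depend only on $n$ and $s$.

\subsection{Function spaces and capacity}

Let $\Phi(x)=c_{n,s}|x|^{-2b}$ be the fundamental solution and $I\tau=\Phi*\tau$. The map $I$ is an isometry of the dual space $\dot H^{-s}$ onto $\dot H^s$, and we write $\|\tau\|^2=\langle\tau,I\tau\rangle$. If $\phi\in W^{N,\infty}$ is supported in $B_8$, then $\|\phi\|_{\dot H^s}$ and the norms of multiplication by $\phi$ on $\dot H^{\pm s}$ are at most $C\|\phi\|_{W^{N,\infty}}$. Cutting off the pole of $\Phi$ gives
\begin{equation}\label{eq-far}
|\nabla^iI\tau(x)|\le C_i\|\tau\|\dist(x,\supp\tau)^{-b-i}.
\end{equation}

For a closed set $F$, let $X(F)$ be the space of all $\tau\in\dot H^{-s}$ supported in $F$. It is the annihilator of $H^s_0(\R^n\setminus F)$. Hence, for $F=\R^n\setminus\Omega$,
\begin{equation}\label{eq-rep}
u_f=If+I\mu,\qquad\|\mu\|\le\|f\|,
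\end{equation}
where $-\mu$ is the orthogonal projection of $f$ onto $X(F)$.

For compact $K$, we define $\mu_K\in X(K)$ and the \emph{capacitary potential} $U_K=I\mu_K$ by requiring that $\langle\nu,U_K\rangle=\langle\nu,1\rangle$ for all $\nu\in X(K)$. The functions admissible for $\capa(K)$ form a coset of $C_c^\infty(\R^n\setminus K)$, so duality gives $\|\mu_K\|^2=\langle\mu_K,1\rangle=\capa(K)$.

\begin{lemma}\label{lem-cap}
There is $\theta\in(0,1/2)$ such that, for compact $K\subset\overline{B_4}$ and $\tau\in X(K)$,
\[
|\langle\tau,\phi\rangle|\le C\capa(K)^{1/2}\|\tau\|\|\phi\|_{W^{N,\infty}(\R^n)},\qquad\|\tau\|_{H^{-s-1}}\le C\capa(K)^\theta\|\tau\|.
\]
\end{lemma}

\begin{proof}
The first bound follows from $\langle\tau,\phi\rangle=\langle\phi\tau,U_K\rangle$. Applied to $\phi=e^{-ix\cdot\xi}$, it gives $\|\tau\|_{H^{-N-n}}\le C\capa(K)^{1/2}\|\tau\|$. Interpolation with $H^{-s}$ gives the second.
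\end{proof}

\subsection{Local behavior of solutions}

Fix a radial $\eta\in C_c^\infty(B_1)$ with $\eta=1$ on $B_{1/2}$. For $k\in\mathbb Z$ and a closed set $F$, let
\[
r_k=4^{-k},\quad B^k=B_{r_k},\quad\eta_k=\eta(\cdot/r_k),\quad\chi_k=\eta_k-\eta_{k+1},\quad\gamma_k=r_k^{-2b}\capa(F\cap\overline{B^{k-1}}).
\]
Then $\gamma_k\le C$. For $F=\R^n\setminus\Omega$ and $x_0=0$, condition \eqref{eq-Wiener} means that $\sum_{k\ge0}\gamma_k=\infty$.

\begin{definition}
An \emph{$F$-state of level $k$} is a pair $(h_k,\tau_k)\in W^{N,\infty}(B^k)\times X(F\cap\overline{B^{k-1}})$ such that $\langle\nu,h_k+I\tau_k\rangle=0$ for all $\nu\in X(F)$ with compact support in $B^k$. It generates states of all higher levels by the linear rule
\[
h_{k+1}=h_k+I((1-\eta_k)\tau_k),\qquad\tau_{k+1}=\eta_k\tau_k.
\]
We measure a state by the scale invariant quantities
\[
a_k=h_k(0),\qquad E_k=\sum_{i=1}^Nr_k^i\|\nabla^ih_k\|_{L^\infty(B^k)},\qquad M_k=r_k^{-b}\|\tau_k\|,
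\]
and put $D_k=E_k+M_k$ and $S_k=|a_k|+D_k$.
\end{definition}

The solution \eqref{eq-rep} gives the states $\tau_k=\eta_{k-1}\mu$, $h_k=u_f-I\tau_k$. For these, the Sobolev inequality shows that
\begin{equation}\label{eq-mean}
\fint_{B^k}|u_f|\,dx\ge|a_k|-CD_k.
\end{equation}

\begin{lemma}\label{lem-step}
Every state satisfies
\begin{gather*}
|a_{k+1}-a_k|\le C\gamma_k^{1/2}M_k,\qquad E_{k+1}\le\tfrac14E_k+C\gamma_k^{1/2}M_k,\\
M_{k+1}\le C\gamma_k^\theta M_k+C\gamma_k^{1/2}(|a_k|+E_k).
\end{gather*}
In particular, $S_{k+1}\le(1+C\gamma_k^\theta)S_k$.
\end{lemma}

\begin{proof}
By scaling, let $k=0$. The first two bounds follow from Lemma \ref{lem-cap} with $\phi=(1-\eta)\nabla^i\Phi(x-\cdot)$, $x\in B^1$. Testing with $\nu=\eta^2\tau_0$, we obtain
\[
\|\eta\tau_0\|^2=\langle\eta\tau_0,I(\eta\tau_0)-\eta I\tau_0\rangle-\langle\eta\tau_0,\eta h_0\rangle.
\]
On bounded sets, $I$ is a pseudodifferential operator of order $-2s$, so its commutator with $\eta$ has order $-2s-1$. The first term is thus at most $C\|\eta\tau_0\|\|\tau_0\|_{H^{-s-1}}$. We conclude by applying Lemma \ref{lem-cap} to both terms.
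\end{proof}

\begin{lemma}\label{lem-thin}
There is $W_0>0$ such that, if $W=\sum_{k\le j<l}\gamma_j\le W_0$, then
\[
|a_l-a_k|+D_l\le2^{k-l}D_k+CW^{1/2}S_k\qquad\text{and}\qquad\sum_{j=k}^lD_j^2\le CS_k^2.
\]
\end{lemma}

\begin{proof}
Let $a^*=\max_{k\le j\le l}|a_j|$. By Lemma \ref{lem-step}, $D_{j+1}\le\frac12D_j+C\gamma_j^{1/2}a^*$. Hence $D_l\le2^{k-l}D_k+CW^{1/2}a^*$ and $(\sum D_j^2)^{1/2}\le2D_k+CW^{1/2}a^*$. By the Cauchy--Schwarz inequality, $|a_j-a_k|\le CW^{1/2}D_k+CWa^*$. For small $W_0$, this gives $a^*\le CS_k$ and the claims.
\end{proof}

\begin{lemma}\label{lem-start}
There is $\eps_0>0$ with the following property. If $F=\R^n\setminus\Omega$ and
\[
\sum_{j\le k}4^{-b(k-j)}\gamma_j^{1/2}\le\eps_0,
\]
then there is $0\le f\in C_c^\infty(\Omega)$ such that $u_f$ has $a_k\ge1/2$ and $S_k\le C$.
\end{lemma}

\begin{proof}
Let $k=0$. The Sobolev inequality shows that $|F\cap B_4|$ is small. We can therefore choose $f\in C_c^\infty((\Omega\cap B_4)\setminus\overline{B_2})$ with $0\le f\le C$ and $If(0)=1$. Then $\|\mu\|\le C$, so $M_j\le C4^{bj}$, and $S_0\le C$ by \eqref{eq-far}. Also $a_j\to1$ as $j\to-\infty$ by \eqref{eq-far}. Lemma \ref{lem-step} now gives $|a_0-1|\le C\eps_0$.
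\end{proof}

\section{Weighted estimates}\label{sec-weighted}

Let $\mathcal W$ be the set of $\varphi\in C^\infty(\R^n\setminus\{0\})$ with $|x|^i|\nabla^i\varphi|\le1$ for $0\le i\le N$. This section contains the proof of the following estimate.

\begin{theorem}\label{thm-weighted}
Assume (a) or (b) of Theorem \ref{thm-Wiener}. If $\tau\in\dot H^{-s}$ has compact support in $\R^n\setminus\{0\}$, then
\begin{equation}\label{eq-weighted}
|I\tau(0)|^2+\big\||x|^{-b}\tau\big\|^2\le C\sup_{\varphi\in\mathcal W}\big\langle\varphi|x|^{-2b}\tau,I\tau\big\rangle.
\end{equation}
\end{theorem}

Weighted positivity corresponds to the single choice $\varphi=1$. By mollification, we may assume that $\tau$ is smooth.

\subsection{Weighted positivity}

For a spherical harmonic $Y$ of degree $\ell$ and $-2b<\re\lambda<0$, the formula for the Fourier transform of homogeneous functions \cite[Chapter IV]{SW} gives
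\[
I(r^{\lambda-2s}Y)=\frac{r^\lambda Y}{P_\ell(\lambda)},\qquad
P_\ell(\lambda)=4^s\frac{\Gamma(\frac{\ell-\lambda}2+s)\,\Gamma(\frac{\ell+\lambda+n}2)}{\Gamma(\frac{\ell-\lambda}2)\,\Gamma(\frac{\ell+\lambda}2+b)}.
\]
We regard $u=I\tau$ and $g=r^{2s}\tau$ as functions on the cylinder $\mathcal M=\R\times S^{n-1}$, with $t=\log r$. Let $\hat g(\ell,y)$ denote the Fourier transform in $t$ of the component of degree $\ell$. Integrals involving $|\hat g|^2$ are taken over $\ell\ge0$ and $y\ne0$, and are normalized by $\int|\hat g|^2=\|g\|_{L^2(\mathcal M)}^2$. We put $z=(\ell-iy)/2$ and $P=P_\ell(iy)$, so that $\hat g=P\hat u$.

By Stirling's formula, $P_\ell(iy)$ and $P_\ell(-b+iy)$ are both $|2z|^{2s}(1+o(1))$ as $|z|\to\infty$, and the latter is positive everywhere. Mellin inversion on the line $\re\lambda=-b$ gives
\begin{equation}\label{eq-norm}
\big\||x|^{-b}\tau\big\|^2=\int\frac{|\hat g|^2}{P_\ell(-b+iy)}\le C\int\frac{|\hat g|^2}{(1+|z|)^{2s}}.
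\end{equation}
Next we invert on $\re\lambda=-\delta$ and let $\delta\to0$. The only pole on the imaginary axis is that of $1/P_0$ at $\lambda=0$, with residue $-c_{n,s}|S^{n-1}|$, and it contributes half of its residue. Since $u(0)=c_{n,s}\int_{\mathcal M}g$, we obtain
\begin{equation}\label{eq-identity}
\big\langle|x|^{-2b}\tau,I\tau\big\rangle=\int_{\mathcal M}ug=\frac{u(0)^2}{2c_{n,s}}+\int\re(1/P)\,|\hat g|^2.
\end{equation}
Here and below, $u(0)$ is the value at the origin of $\R^n$.

\begin{proof}[Proof of Theorem \ref{thm-weighted} in case (a)]
The symbol $P$ is the product of a positive continuous function and
\[
Q(z)=\frac{\Gamma(z+s)\,\Gamma(z+b)}{\Gamma(z)\,\Gamma(z+s+b)}.
\]
By Lemma \ref{lem-Q}, $\re(1/P)>0$ for $z\ne0$. Near the origin, $1/Q(z)=c(z^{-1}+\mathfrak d(n,s)+O(z))$ with $c>0$, and hence
\begin{equation}\label{eq-origin}
\lim_{y\to0}\re(1/P_0(iy))=c'\,\mathfrak d(n,s),\qquad c'>0.
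\end{equation}
Together with the behavior at infinity, this gives $\re(1/P)\ge c(1+|z|)^{-2s}$. Now \eqref{eq-norm} and \eqref{eq-identity} yield \eqref{eq-weighted} with $\varphi=1$.
\end{proof}

\subsection{Beyond weighted positivity}

We now assume (b) and write $s=1+\eps$. Thus $\eps$ is as small as we wish. In this subsection, $C$ and $c$ depend \emph{only on $\vartheta$}.

We identify operators on $\mathcal M$ with their symbols, and we rescale the gradient and the divergence by the factor $1/(n-2)$. With $p=n/2-1$ and $w=z/p$, let
\[
\Lambda=-\dv\nabla=\re w+|w|^2,\qquad\A=\Lambda-\frac{\partial_t}{n-2}=w(1+\bar w).
\]
Then $P=(2p)^{2s}\A H$, where
\[
H=p^{-2\eps}\,\frac{\Gamma(z+1+\eps)}{\Gamma(z+1)}\,\frac{\Gamma(\bar z+b+\eps)}{\Gamma(\bar z+b)}.
\]
For $\re\zeta\ge1$, we have $\re\psi(\zeta)=\log|\zeta|+O(1)$ and $|\im\psi(\zeta)|\le C\min\{1,|\im\zeta|\}$. Integrating these bounds and using $p^\eps\le2$, we get
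\begin{equation}\label{eq-H}
\begin{gathered}
c(1+\Lambda)^\eps\le|H|\le C(1+\Lambda)^\eps,\qquad|\arg H|\le C\eps\min\{1,p|w|\},\\
|\A H|^2\le C\Lambda(1+\Lambda)^{1+2\eps},\qquad\A H=\Lambda^{1+\eps}\big(1+O(\eps+\Lambda^{-1/2})\big)\ \text{ if }\Lambda\ge1.
\end{gathered}
\end{equation}

Let $\mathcal G$ be the space of bounded smooth functions on $\mathcal M$ that tend to zero as $t\to+\infty$ and whose derivatives of positive order belong to $L^1\cap L^\infty$. It contains $u$. By an \emph{averaging operator} we mean a Markov kernel on $\mathcal M$ commuting with translations and rotations. Such an operator preserves integrals, contracts $L^1$ and $L^\infty$, preserves $\mathcal G$, and commutes with $\A$. Examples are $e^{-\rho\Lambda}$ and $m(\A+m)^{-1}$ for $\rho,m>0$. So are $e^{-\rho z}$ and $e^{-\rho\bar z}$, which are Poisson integrals on the sphere composed with translations.

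The constant $\log2$ comes from the number $1/2$ in the next lemma. Its proof combines Kato's inequality with real interpolation.

\begin{lemma}\label{lem-Kato}
Let $\K$ be $q$ times an averaging operator, where $0<q<1/2$. Let $f\in\mathcal G$ and $R=(f\,\A(f-\K f))_+$. Then
\[
m\|\A(\A+m)^{-1}f\|_2^2\le4(\tfrac12-q)^{-2}\|R\|_1\quad\text{for all }m>0.
\]
\end{lemma}

\begin{proof}
For $\lambda>0$, let
\[
\mathcal N(\lambda)=\inf\{\|\A f_1\|_1:f_1\in\mathcal G,\ \|f-f_1\|_\infty\le\lambda\}<\infty.
\]
Take an admissible $f_1$ and put $v=f-\K(f-f_1)$. Then $|v-f|\le q\lambda$ and $\A v=\A(f-\K f)+\K\A f_1$. Choose a smooth convex $\Psi$ with $\Psi=0$ on $(-\infty,\lambda/2]$, $0\le\Psi'\le1$, and $\Psi(x)\ge x-(1-q)\lambda$. On $\{v>\lambda/2\}$ we have $f>(\frac12-q)\lambda$, and therefore
\[
\A\Psi(v)\le\Psi'(v)\A v\le\mathbf 1_{\{v>\lambda/2\}}\Big(\frac R{|f|}+|\K\A f_1|\Big).
\]
Since $\Psi(v)$ is nonnegative and vanishes at $t=+\infty$, we have $\int\A\Psi(v)\ge0$. Thus $\|\A\Psi(v)\|_1$ is at most twice the integral of the right-hand side. The same holds for $-v$, on a disjoint set. The function $\Psi(v)-\Psi(-v)$ differs from $f$ by at most $(1-q)\lambda+q\lambda$, so it is admissible. Taking the infimum over $f_1$, we obtain
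\[
\mathcal N(\lambda)\le2q\,\mathcal N(\lambda)+2\int_{\{|f|>(\frac12-q)\lambda\}}\frac R{|f|}.
\]
Hence $\int_0^\infty\mathcal N\,d\lambda\le(\frac12-q)^{-2}\|R\|_1$.

Let $V=\A(\A+m)^{-1}f$. For admissible $f_1$, we have $|V|\le2\lambda+|(\A+m)^{-1}\A f_1|$, so $\|(|V|-2\lambda)_+\|_1\le\mathcal N(\lambda)/m$. Integration in $\lambda$ finishes the proof.
\end{proof}

We put $\sigma=\A Hu=(2p)^{-2s}g$, $u_\rho=e^{-\rho\Lambda}u$, $\sigma_\rho=e^{-\rho\Lambda}\sigma$, and
\[
\D=\int\Lambda(1+\Lambda)^\eps|\hat u|^2<\infty.
\]
The next lemma says that smoothing at a suitable scale almost preserves an upper bound for $u\sigma$.

\begin{lemma}\label{lem-product}
There is $\rho\in[\eps^{1/2},\eps^{1/4}]$ such that
\[
\|(u_\rho\sigma_\rho)_+\|_1\le\|e^{-\rho\Lambda}(u\sigma)\|_1+C|\log\eps|^{-1/2}\D.
\]
\end{lemma}

\begin{proof}
Differentiating $e^{-(\rho-a)\Lambda}(u_a\sigma_a)$ in $a$, we find
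\begin{equation}\label{eq-interp}
u_\rho\sigma_\rho=e^{-\rho\Lambda}(u\sigma)-2\int_0^\rho e^{-(\rho-a)\Lambda}\big[\dv(\sigma_a\nabla u_a)+\sigma_a\Lambda u_a\big]\,da.
\end{equation}
Since $\mathcal M$ has nonnegative Ricci curvature, $\|\nabla e^{-a\Lambda}\phi\|_\infty\le a^{-1/2}\|\phi\|_\infty$ in every dimension; see \cite[Theorem 4.7.2]{BGL}. By duality, the divergence term in \eqref{eq-interp} has $L^1$ norm at most $2\D^{1/2}J(\rho)$, where
\[
J(\rho)=\int_0^\rho\frac{\|\sigma_a\|_2}{(\rho-a)^{1/2}}\,da=\int_0^1\frac{\rho^{1/2}\|\sigma_{\rho x}\|_2}{(1-x)^{1/2}}\,dx.
\]
By \eqref{eq-H}, $\int_0^1a^\eps\|\sigma_a\|_2^2\,da\le C\D$. Minkowski's inequality then gives $\int_0^1J(\rho)^2\rho^{\eps-1}\,d\rho\le C\D$. We can thus fix $\rho\in[\eps^{1/2},\eps^{1/4}]$ with $J(\rho)^2\le C\D/|\log\eps|$.

For the last term in \eqref{eq-interp}, we use $-\sigma_a\Lambda u_a\le a^\eps|\sigma_a-a^{-\eps}\Lambda u_a|^2$. The positive part of this term therefore has $L^1$ norm at most $2\int\Xi\,|\hat u|^2$, where
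\[
\Xi=\int_0^\rho a^\eps|\A H-a^{-\eps}\Lambda|^2e^{-2a\Lambda}\,da.
\]
By \eqref{eq-H}, we always have $\Xi\le C\rho^{1-\eps}\Lambda(1+\Lambda)^{1+2\eps}$. For $\Lambda\ge1$, the substitution $x=a\Lambda$ gives $\Xi\le C\Lambda^{1+\eps}(\eps^2+\Lambda^{-1})$. We use the first bound for $\Lambda\le\rho^{-1/2}$ and the second otherwise. This yields $\Xi\le C(\eps^2+\rho^{1/4})\Lambda(1+\Lambda)^\eps$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-weighted} in case (b)]
Let $\rho$ be as in Lemma \ref{lem-product}, and put $f=u_\rho$ and $\Theta=\|e^{-\rho\Lambda}(u\sigma)\|_1$. Note that $\int u\sigma\le\Theta$.

We first remove the unbounded part of $H$. Let $X,X'\ge0$ be independent random variables such that $e^{-X}$ and $e^{-X'}$ have Beta distributions with parameters $(n+1,\eps)$ and $(b,\eps)$. Then $\mathcal S=\mathbb E\,e^{-Xz-X'\bar z}$ is an averaging operator. The Beta integral gives
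\[
\mathcal SH=c_0\prod_{k=1}^n\frac{z+k}{z+k+\eps}=c_0(1-\K),\qquad\K=\sum_{k=1}^n\frac{c_k}{z+k+\eps},
\]
where $c_0=1+O(\eps)$ and $c_k=\eps\prod_{j\ne k}\frac{j-k-\eps}{j-k}>0$. Hence $\K$ is $q$ times an averaging operator, with
\[
1-q=\prod_{k=1}^n(1+\eps/k)^{-1}\ge e^{-\eps(1+\log n)}\ge e^{-\vartheta-\eps}.
\]
Since $\vartheta<\log2$, we have $q\le\frac12-c$ when $n_0$ is large.

The first and second moments of $X$ and $X'$ are $O(\eps/n)$ and $O(\eps/n^2)$, so $1-\re\mathcal S\le C\eps\Lambda$. Also $\|\sigma_\rho\|_2^2\le C\D/\rho$ by \eqref{eq-H}. The Cauchy--Schwarz inequality for the kernel of $\mathcal S$ gives
\[
\|f\,\mathcal S\sigma_\rho-\mathcal S(f\sigma_\rho)\|_1\le\Big(2\int(1-\re\mathcal S)|\hat f|^2\Big)^{1/2}\|\sigma_\rho\|_2\le C\eps^{1/4}\D.
\]
As $\mathcal S\sigma_\rho=c_0\A(f-\K f)$, Lemmas \ref{lem-Kato} and \ref{lem-product} show that
\begin{equation}\label{eq-Besov}
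\mathcal B:=\sup_{m>0}m\|\A(\A+m)^{-1}f\|_2^2\le C\Theta+C|\log\eps|^{-1/2}\D.
\end{equation}

Let us next estimate the negative part of \eqref{eq-identity}. Since $\A=\Lambda+i\im w$, it follows from \eqref{eq-H} that
\[
\re(\A H)\ge c\Lambda(1+\Lambda)^\eps-C\eps|w|\min\{1,p|w|\}\mathbf 1_{\{|w|\le1\}}.
\]
For $|w|\le1$, we have $|w|\le|\A|\le2|w|$ and $|\hat u|\le C|\hat f|$, and hence
\[
|w|\min\{1,p|w|\}\,|\hat u|^2\le C\int_{1/p}^2\frac{m|\A|^2|\hat f|^2}{|\A+m|^2}\frac{dm}m.
\]
By \eqref{eq-identity}, $\int\re(\A H)|\hat u|^2\le\int u\sigma\le\Theta$. Therefore $\D\le C\Theta+C\eps\log(2p)\,\mathcal B$. Since $\eps\log(2p)\le1$, we can insert \eqref{eq-Besov} and absorb the last term when $n_0$ is large. Thus $\D\le C\Theta$.

From here on, constants may again depend on $n$ and $s$. By \eqref{eq-norm}, \eqref{eq-identity}, and \eqref{eq-H}, the left-hand side of \eqref{eq-weighted} is at most $C(\D+\Theta)\le C\Theta$. Finally, $\Theta=\int u\sigma\,e^{-\rho\Lambda}\phi$ for some $|\phi|\le1$, and $e^{-\rho\Lambda}\phi\in C\mathcal W$ because $\rho\ge\eps^{1/2}$.
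\end{proof}

\section{Capacitary potentials}\label{sec-potential}

In this section, $d\in\{n,n-1\}$, $1<s<d/2$, and $\alpha=d-2s$. We write $x'$ for the first $d$ coordinates of $x$ and put $\mathcal T_\rho=\{|x'|\le\rho\}$. A cut-off function, estimated by interpolation between $L^2$ and $\dot H^N$, shows that $\capa(\mathcal T_\rho\cap\overline{B_4})\le C\rho^\alpha$. Hence
\begin{equation}\label{eq-tube}
F\cap\overline{B^{k-1}}\subset\mathcal T_\rho\quad\Longrightarrow\quad\gamma_k\le C(\rho/r_k)^\alpha.
\end{equation}

A \emph{screen} is a compact set $Z\subset\{1/2\le|x'|\le2\}$. For $F=Z$, we have $\gamma_k\le C4^{\alpha k}$ for all $k$, and $\gamma_k=0$ for $k\ge2$. By Lemma \ref{lem-step}, every $Z$-state satisfies
\begin{equation}\label{eq-stable}
S_l\le CS_k\quad\text{for }l\ge k,
\end{equation}
uniformly in $Z$. The function $1-U_Z$ defines $Z$-states with $\tau_k^*=-\eta_{k-1}\mu_Z$, whose quantities we mark with a star. By \eqref{eq-far}, $a_k^*\to1$ and $D_k^*\to0$ as $k\to-\infty$. In particular, $S_k^*\le C$ for all $k$.

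\subsection{Screens with large potentials}

The following construction is a homogenization argument in the spirit of Cioranescu--Murat \cite{CM}. The holes are large enough to prescribe the values of a function on a sphere, but too small to prescribe its normal derivative.

Take a maximal $1/i$-separated subset of $S^{d-1}$. Let $Y_i\subset\R^d$ be the union of the closed balls of radius $\rho_i=i^{-(d-1)/(\alpha+1)}$ around its points. Since $s>1$, we have $i\rho_i\to0$, so the balls are disjoint for large $i$.

\begin{lemma}\label{lem-screen}\leavevmode
\begin{enumerate}[(i)]
\item If $d=n$ and $Z_i=Y_i$, then $U_{Z_i}(0)\to\kappa(n,s)$.
\item If $d=n-1$, there are $R\ge1$ and $c_*>0$ such that, for every $T\ge R$, the sets $Z_i=Y_i\times[-T,R]$ satisfy $\liminf_iU_{Z_i}(0)>\kappa(d,s)+c_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega$ be the normalized surface measure on $S^{d-1}$. Move the mass of each Voronoi cell to the corresponding ball of $Y_i$, spread it uniformly, and call the result $\omega_i$. The self-energies of the balls add up to at most $Ci^{1-d}\rho_i^{-\alpha}=C\rho_i$. The remaining part of the energy converges to that of $\omega$ by dominated convergence, since $\alpha<d-1$. As $\omega_i\to\omega$ weakly, we have $\omega_i\to\omega$ in $\dot H^{-s}(\R^d)$.

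Suppose that $\phi\in C_c^\infty(\R^n)$ vanishes on $\{|x'|=1\}$. Let $\phi_i=\phi\sum_y\eta((x'-y)/4\rho_i)$, where $y$ runs over the centers. Then $\phi_i=\phi$ near $Z_i$ and $\|\nabla^j\phi_i\|_2^2\le C_\phi i^{d-1}\rho_i^{d+2-2j}$ for $0\le j\le N$. By interpolation, $\|\phi_i\|_{\dot H^s}^2\le C_\phi\rho_i\to0$.

The sequence $\mu_{Z_i}$ is bounded. Take a weak limit of a subsequence, and let $\mu$ be its average over the rotations of $\R^d$. Then $U_{Z_i}(0)\to I\mu(0)$ along this subsequence. By the preceding paragraph, $\mu$ annihilates all test functions vanishing on $\{|x'|=1\}$.

(i) Here $\mu=m\omega$ with $m\in\R$. Passing to the limit in $\langle\omega_i,U_{Z_i}\rangle=1$, we obtain $m\|\omega\|^2=1$. For $e\in S^{d-1}$, the Beta integral gives
\begin{equation}\label{eq-Beta}
\int|e-y|^{-\alpha}\,d\omega(y)=1/\kappa(d,s).
\end{equation}
Hence $I\mu(0)=\kappa(n,s)$.

(ii) Let $J=[-T,R]$ and $\kappa=\kappa(d,s)$, which exceeds $1$ by Lemma \ref{lem-kappa}. Note that $2b=\alpha+1$. Now $\mu=\omega\otimes m$ for a distribution $m$ supported in $J$. For $t\in\R$, put
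\[
G_0(t)=\Phi(e,t),\qquad G_1(t)=\int\Phi(e-y,t)\,d\omega(y),\qquad V=G_1*m.
\]
Thus $I\mu(0)=\langle m,G_0\rangle$, and $V(t)$ is the mean of $I\mu$ over $S^{d-1}\times\{t\}$. The Fourier transform shows that
\begin{equation}\label{eq-tensor}
\|\nu\otimes\phi\|\le\|\nu\|_{\dot H^{-s}(\R^d)}\|\phi\|_{L^2(\R)}.
\end{equation}
Hence $V\in L^2(\R)$. Testing $U_{Z_i}$ with $\omega_i\otimes\phi$, where $\phi$ is smooth and supported in $J$, we find that $V=1$ a.e.\ in $J$.

We have $\hat G_1(\xi)=c\int|\hat\omega(\xi')|^2(|\xi'|^2+\xi^2)^{-s}\,d\xi'\ge c(1+|\xi|)^{-2s}$. Define $G$ by $\hat G=\hat G_0/\hat G_1$. By \eqref{eq-Beta}, $\hat G(0)=\kappa$. Away from the origin, $\hat G$ is smooth and decays rapidly with all its derivatives. The Fourier transform of $\Phi(x',\cdot)$ is a multiple of $(|\xi|/|x'|)^{\alpha/2}K_{\alpha/2}(|x'||\xi|)$. The series for this Bessel function shows that, near the origin,
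\[
\hat G_j=A_j+A_j'\,\Upsilon\qquad(j=0,1),
\]
where $A_j$ and $A_j'$ are smooth functions with $A_0'(0)=A_1'(0)$. Here $\Upsilon(\xi)=|\xi|^\alpha$, multiplied by $\log|\xi|$ if $\alpha$ is an even integer. Expanding the quotient, we see that $\hat G-(1-\kappa)\hat G_0/\hat G_1(0)$ is smooth up to a remainder whose derivatives of every order $l$ are $O(|\xi|^{\alpha+\delta-l})$, for some $\delta>0$. Consequently,
\begin{equation}\label{eq-tail}
G(t)=-(c+o(1))|t|^{-2b}\quad\text{as }|t|\to\infty,\qquad c>0.
\end{equation}
By Plancherel's theorem,
\begin{equation}\label{eq-gain}
I\mu(0)=\int_\R GV\,dt=\kappa-\int_{\R\setminus J}G\,(1-V)\,dt.
\end{equation}

It remains to show that $V$ is small outside $J$. For the states of $1-U_{Z_i}$, Lemma \ref{lem-step} and $S_k^*\le C$ give $M_{k+1}^*\le\frac12M_k^*+Cr_k^{-\alpha/2}$ for all $k\le0$. Hence $M_k^*\le Cr_k^{-\alpha/2}$. In the limit, $\|\eta_k\mu\|\le Cr_k^{1/2}$ for $k\le0$, uniformly in $J$.

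Let $r=r_{k+2}$ be large. By \eqref{eq-far} and summation over annuli, $(1-\eta_k)\mu$ contributes $O(r^{-\alpha/2})$ to $V$ on $[-r,r]$. The contribution of $\eta_k\mu$ has $L^2$ norm at most $Cr^{1/2}$ by \eqref{eq-tensor}, and is bounded by $Cr^{1/2}\dist(t,J)^{-b}$ by \eqref{eq-far}. Splitting at distance $\delta r$ from $J$, we obtain
\[
\frac1r\int_{[-r,r]\setminus J}|V|\,dt\le C(\delta^{1/2}+\delta^{-b}r^{-\alpha/2})\quad\text{for all }\delta\in(0,1).
\]
The left-hand side thus tends to zero as $r\to\infty$, uniformly in $J$. By \eqref{eq-tail}, $\int_{\R\setminus J}|GV|=o(R^{-\alpha})$ and $-\int_{\R\setminus J}G\ge cR^{-\alpha}$ as $R\to\infty$, uniformly in $T\ge R$. The claim follows from \eqref{eq-gain} once $R$ is fixed large.
\end{proof}

\subsection{Solutions across screens}

We show that a solution is multiplied by approximately $1-U_Z(0)$ when it crosses a screen $Z$.

\begin{lemma}\label{lem-cross}
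For every $\eps>0$, there is an integer $L\ge3$ with $2^{-\alpha L}\le\eps$ and the following property. For every screen $Z$ there is $\delta>0$ such that, if
\begin{equation}\label{eq-close}
Z\subset F\qquad\text{and}\qquad F\cap\overline{B^{-L-1}}\subset(Z+\overline{B_\delta})\cup\mathcal T_\delta,
\end{equation}
then every $F$-state of level $-L$ satisfies
\[
|a_L-(1-U_Z(0))a_{-L}|+D_L\le\eps S_{-L}.
\]
\end{lemma}

\begin{proof}
Let $S_{-L}\le1$, and assume first that $F=Z$. We write $o(1)$ for quantities that tend to zero as $L\to\infty$, uniformly in $Z$. At the level $k=-\lfloor L/2\rfloor$, Lemma \ref{lem-thin} gives $|a_k-a_{-L}|+D_k=o(1)$ and $|a_k^*-1|+D_k^*=o(1)$. We subtract $a_{-L}$ times the starred state and apply \eqref{eq-stable}. Since $a_L^*=1-U_Z(0)$, we obtain
\[
|a_L-(1-U_Z(0))a_{-L}|=o(1).
\]

Now fix $L$ large and consider sets $F_i$ satisfying \eqref{eq-close} with $\delta_i\to0$, together with $F_i$-states having $S_{-L}\le1$. Along a subsequence, their first components converge uniformly and in $H^s_{\mathrm{loc}}$, and their second components converge weakly to some $\tau$ supported in $Z\cup\mathcal T_0$. The set $\mathcal T_0$ is disjoint from $Z$, and its compact subsets have capacity zero. Thus $\tau\in X(Z)$ by Lemma \ref{lem-cap}. The limit is therefore a $Z$-state with $S_{-L}\le1$, and $a_{\pm L}$ converge to the corresponding values for this state.

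Finally, \eqref{eq-tube} and Lemma \ref{lem-step} give $S_2\le C$ for the $F_i$-states, while $\gamma_k\to0$ as $i\to\infty$ for $2\le k\le L$. Hence $\limsup_iD_L\le C4^{-L}$. The asserted inequality holds along the subsequence for large $i$, which proves the existence of $\delta$.
\end{proof}

\begin{lemma}\label{lem-iterate}
There are $\eps_*,k_*,C_*>0$ with the following property. Let $\eps_*\ge\eps_1\ge\eps_2\ge\cdots>0$, let $Z_j$ be screens with $\lambda_j:=|1-U_{Z_j}(0)|\ge1/2$, and let $L_j,\delta_j$ be given by Lemma \ref{lem-cross}. Let $k_j$ be integers such that $l_j=k_j-L_j$ satisfies $l_1\ge k_*$ and $l_{j+1}>k_j+L_j$. Suppose that $F=\R^n\setminus\Omega$ satisfies, for all $j\ge1$:
\begin{enumerate}[(i)]
\item \eqref{eq-close} holds for $r_{k_j}^{-1}F$, $Z_j$, $L_j$, and $\delta_j$;
\item $F\cap\overline{B^1}\subset\mathcal T_{3r_{k_1}}$ and $F\cap\overline{B^{k_j+L_j-1}}\subset\mathcal T_{3r_{k_{j+1}}}$.
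\end{enumerate}
Then there is $0\le f\in C_c^\infty(\Omega)$ such that
\[
\fint_{B^{l_j}}|u_f|\,dx\ge\frac14\prod_{i<j}(\lambda_i-C_*\eps_i)>0\quad\text{for all }j\ge2.
\]
\end{lemma}

\begin{proof}
By (ii) and \eqref{eq-tube}, the sum in Lemma \ref{lem-start} at the level $l_1$ is at most $C(4^{-bk_*}+\eps_*)$. Hence there is $f$ with $a_{l_1}\ge1/2$ and $S_{l_1}\le C_1a_{l_1}$, where $C_1\ge2$. We apply Lemma \ref{lem-cross} from $l_j$ to $k_j+L_j$. From there to $l_{j+1}$ we apply Lemma \ref{lem-thin}, with $W\le C4^{-\alpha L_{j+1}}\le C\eps_j^2$. Since $\lambda_j\le C$, this gives
\[
\big||a_{l_{j+1}}|-\lambda_j|a_{l_j}|\big|+D_{l_{j+1}}\le C\eps_jS_{l_j}.
\]
For small $\eps_*$, induction yields $S_{l_j}\le C_1|a_{l_j}|$, $|a_{l_{j+1}}|\ge(\lambda_j-C_*\eps_j)|a_{l_j}|$, and $D_{l_{j+1}}\le C\eps_*|a_{l_{j+1}}|$. We conclude by \eqref{eq-mean}.
\end{proof}

\section{Wiener criterion}\label{sec-Wiener}

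Throughout this section, $F=\R^n\setminus\Omega$.

\subsection{The sufficient condition}

We shall use the inequality
\begin{equation}\label{eq-orth}
\sum_j\|\chi_j\tau\|^2\le C\|\tau\|^2.
\end{equation}
By duality, it is equivalent to $\|\sum_j\chi_jv_j\|_{\dot H^s}^2\le C\sum_j\|v_j\|_{\dot H^s}^2$. To see the latter, recall that the kernel of $(-\Delta)^s$ is $O(|x-y|^{-n-2s})$ off the diagonal, and that $\|\chi_jv\|_{L^1}\le Cr_j^{n/2+s}\|v\|_{\dot H^s}$. The scalar product of $\chi_iv_i$ and $\chi_jv_j$ is therefore at most $C4^{-|i-j|(n/2+s)}\|v_i\|_{\dot H^s}\|v_j\|_{\dot H^s}$ in absolute value, which suffices.

\begin{lemma}\label{lem-key}
Assume that \eqref{eq-weighted} holds and that $0\in\Omega$. Then the states of $u_f$ satisfy
\[
\Sigma_k:=u_f(0)^2+\sum_{j\ge k}D_j^2\le CS_k^2.
\]
\end{lemma}

\begin{proof}
Let $k=0$. Since $0\in\Omega$, we have $\tau_j=0$ for large $j$. Fix $\zeta\in C_c^\infty(B_3\setminus\overline{B_2})$ with $I\zeta(0)=1$, and put $\tau=\tau_1+a_1\zeta$ and $v=I\tau-u_f$. Then
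\[
v=a_1I\zeta-h_0-I(\tau_0-\tau_1)\ \text{ in }B^0,\qquad v=a_1I\zeta-h_1\ \text{ in }B^1.
\]
Thus $v(0)=0$, $\|v\|_{W^{N,\infty}(B^1)}\le CS_0$, and $\|\chi_0v\|_{\dot H^s}\le CS_0$. By scaling, $\|\chi_jv\|_{\dot H^s}\le Cr_j^{b+1}S_0$ for all $j\ge0$.

Let $\phi=\varphi|x|^{-2b}$ with $\varphi\in\mathcal W$. Since $\phi\tau_1\in X(F)$ annihilates $u_f$ and $\tau_1=\sum_{j\ge0}\chi_j\tau_j$, we have
\[
\langle\phi\tau,I\tau\rangle=a_1\langle\phi\zeta,I\tau\rangle+\sum_{j\ge0}\langle\tau_j,\phi\chi_jv\rangle\le CS_0^2+CS_0\sum_{j\ge0}4^{-j}M_j.
\]
By \eqref{eq-weighted}, the same bound holds for $u_f(0)^2+\||x|^{-b}\tau_1\|^2$. For $j\ge2$,
\[
M_j\le C\sum_{i\ge j-1}4^{-b(i-j)}\big\|\chi_i|x|^{-b}\tau_1\big\|,
\]
so \eqref{eq-orth} gives $\sum_{j\ge0}M_j^2\le CS_0^2+C\||x|^{-b}\tau_1\|^2$. Young's inequality now shows that $u_f(0)^2+\sum_{j\ge0}M_j^2\le CS_0^2$. Finally, $\sum_{j\ge0}E_j^2\le CE_0^2+C\sum_{j\ge0}M_j^2$ by Lemma \ref{lem-step}.
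\end{proof}

The concluding iteration follows the scheme of Maz'ya \cite{Maz1}.

\begin{proof}[Proof of the sufficiency in Theorem \ref{thm-Wiener}]
We move the origin to $x\in\Omega$. Let $K=F\cap\overline{B^{k+1}}$. Testing the state of level $k$ with $\mu_K$, we get
\[
|a_k|\capa(K)=|\langle\mu_K,h_k-a_k+I\tau_k\rangle|\le C\capa(K)^{1/2}r_k^bD_k.
\]
Hence $\gamma_{k+2}a_k^2\le CD_k^2$. By Theorem \ref{thm-weighted} and Lemma \ref{lem-key},
\[
\gamma_{k+2}\Sigma_k\le CD_k^2=C(\Sigma_k-\Sigma_{k+1}).
\]
It follows that $u_f(x)^2\le CS_0^2\exp(-c\sum_{k\ge2}\gamma_k)$. By \eqref{eq-far} and \eqref{eq-rep}, $S_0\le C(n,s,f)$. Since $B_{r_k}(x_0)\subset B_{r_{k-1}}(x)$ whenever $r_k\ge|x-x_0|$, we arrive at \eqref{eq-decay}.
\end{proof}

\subsection{The necessary condition}

No weighted estimate is needed in this direction.

\begin{proof}[Proof of the necessity in Theorem \ref{thm-Wiener}]
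Let $x_0=0$ and suppose that $\sum_{j\ge0}\gamma_j<\infty$. For every large $k$, Lemma \ref{lem-start} provides $f\in C_c^\infty(\Omega)$ with $a_k\ge1/2$ and $S_k\le C$. If $k$ is large enough, Lemma \ref{lem-thin} shows that $a_l\ge1/4$ for all large $l$ and that $D_l\to0$. By \eqref{eq-mean}, $\liminf_l\fint_{B^l}|u_f|\,dx\ge1/4$. Since $u_f=0$ a.e.\ outside $\Omega$, the origin is irregular.
\end{proof}

\subsection{Counterexamples}

Both constructions are applications of Lemma \ref{lem-iterate}.

\begin{proof}[Proof of Theorem \ref{thm-failure}]
Let $d=n$ and $\eps_j=2^{-j}\min\{\eps_*,1\}$. By Lemma \ref{lem-screen} (i), there are screens $Z_j$, each a finite union of disjoint closed balls, with $\lambda_j\ge\kappa(n,s)-1-\eps_j$. If $k_j$ increases fast enough, then the domain
\[
\Omega=B_1\setminus\Big(\{0\}\cup\bigcup_{j\ge1}r_{k_j}Z_j\Big)
\]
satisfies the assumptions of Lemma \ref{lem-iterate}. The products in that lemma stay away from zero if $\kappa(n,s)\ge2$, and tend to infinity if $\kappa(n,s)>2$. On the other hand, \eqref{eq-far} gives $1\le U_{Z_j}(0)\le C\capa(Z_j)^{1/2}$. Hence $\gamma_{k_j}\ge c$, and \eqref{eq-Wiener} holds at the origin.
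\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Lipschitz}]
Let $d=n-1$, and let $R$ and $c_*$ be as in Lemma \ref{lem-screen} (ii). Choose $\eps\le\eps_*$ so small that $C_*\eps\le c_*/2$ and $T:=4^{L+1}\ge R$, where $L$ is given by Lemma \ref{lem-cross}. Recall that $L$ does not depend on the screen. Next fix $Y=Y_i$ such that $Z=Y\times[-T,R]$ satisfies $U_Z(0)\ge2+c_*$, and let $\delta$ correspond to $Z$.

For a large integer $\Pi$ and a large number $A$, we set $k_j=j\Pi$ and
\begin{gather*}
F_0=\{0\}\cup\bigcup_{j\ge1}r_{k_j}(Y\times\{R\}),\qquad\phi(x')=\max_{y\in F_0}(y_n-A|x'-y'|),\\
\Omega=\{x\in B_1:x_n>\phi(x')\}.
\end{gather*}
The function $\phi$ is Lipschitz, $\phi\le1/2$, and $\phi<-1$ for $|x'|\ge1/2$. Hence $\Omega$ is a Lipschitz domain. Since $y_n\le2R|y'|$ on $F_0$, we have $\phi(0)=0$, so $0\in\partial\Omega$. Moreover, $r_{k_j}Z\subset F$ for all $j$.

If $x\in F\cap B_1$, then there is $y\in F_0$ with
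\[
A|x'-y'|\le y_n-x_n\le2R|x'-y'|+(2R+1)|x|.
\]
We take $A$ so large, depending on $\Pi$, that this implies
\begin{equation}\label{eq-near}
|x'-y'|\le4^{-\Pi}|x|\qquad\text{and}\qquad x_n\le y_n.
\end{equation}
Suppose that $|x|\le Tr_{k_j}$. For large $\Pi$, \eqref{eq-near} excludes all generations of $F_0$ before the $j$-th. If $y$ belongs to the $j$-th generation, then $x/r_{k_j}\in Z+\overline{B_\delta}$. Otherwise $|x'|/r_{k_j}\le(2+T)4^{-\Pi}\le\delta$. This proves (i) of Lemma \ref{lem-iterate}. If $|x|\le r_{k_j+L-1}$, then the $j$-th generation is excluded too, and $|x'|\le3r_{k_{j+1}}$. Likewise, $|x'|\le3r_{k_1}$ on $F\cap B_1$. This proves (ii).

Lemma \ref{lem-iterate} now gives $\fint_{B^{j\Pi-L}}|u_f|\,dx\ge\frac14(1+c_*/2)^{j-1}$ for $j\ge2$, which is the asserted power growth. The statement on integer orders follows from Lemma \ref{lem-kappa}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-range}]
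The positive statements follow from Theorem \ref{thm-Wiener} and Lemma \ref{lem-Q}. The negative ones follow from Theorem \ref{thm-failure} and Lemma \ref{lem-kappa}.
\end{proof}

\appendix

\section{Inequalities for the Gamma function}\label{sec-gamma}

\begin{lemma}\label{lem-Q}
We have $\mathfrak d(n,s)>0$ if $\min\{s,b\}\le1$ or $n\le7$. Whenever $\mathfrak d(n,s)>0$, we have $\re Q(z)>0$ for $\re z\ge0$, $z\ne0$.
\end{lemma}

\begin{proof}
Write $\mathfrak d(n,s)=D(s,b)$, where $D(s,b)=\psi(s+b)+\psi(1)-\psi(s)-\psi(b)$. This function is symmetric and decreasing in each variable, and $D(1,b)=1/b>0$. For $n\le7$, the concavity of $\psi$ gives
\[
D(s,b)\ge D(\tfrac n4,\tfrac n4)\ge D(\tfrac74,\tfrac74)=4\log2+\tfrac25-\pi>0.
\]

Assume that $D(s,b)>0$ and, by symmetry, that $s\le b$. Since $D(2,2)=-1/6$, we have $s<2$. Fix $y>0$ and let $A(x)=\arg(x+iy)=\int_x^\infty y(\xi^2+y^2)^{-1}\,d\xi$. The product formula for $\Gamma$ shows that an argument of $Q(iy)$ is
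\[
\Theta=\sum_{k\ge0}\big[A(k)+A(k+s+b)-A(k+s)-A(k+b)\big].
\]
As $A$ is strictly convex on $[0,\infty)$, we have $\Theta>0$. Let $\nu_a(\xi)=\#\{k\ge0:k+a\le\xi\}$ and $\nu=(\nu_s-\nu_1)+(\nu_b-\nu_{s+b})$. Using $\sum_k(A(k)-A(k+1))=\pi/2$, we obtain
\[
\frac\pi2-\Theta=\int_0^\infty\frac{y\,\nu(\xi)}{\xi^2+y^2}\,d\xi,\qquad D(s,b)=\int_0^\infty\frac{\nu(\xi)}{\xi^2}\,d\xi.
\]
If $s\le1$, then $\nu\ge0$ and $\nu\not\equiv0$, so $\Theta<\pi/2$. If $1<s<2$, then $\nu_s-\nu_1\in\{-1,0\}$, while $\nu_b-\nu_{s+b}$ vanishes on $(0,b)$ and is at least $1$ on $[b,\infty)$. Thus $\nu\le0$ on $(0,b)$ and $\nu\ge0$ on $[b,\infty)$. Since $\xi^2/(\xi^2+y^2)$ is increasing,
\[
\frac\pi2-\Theta\ge\frac{yb^2}{b^2+y^2}D(s,b)>0.
\]
Therefore $\re Q(\pm iy)>0$. Since $Q(0)=0$ and $Q(z)\to1$ at infinity in the right half-plane, the minimum principle completes the proof.
\end{proof}

\begin{lemma}\label{lem-kappa}
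We have $\kappa(n,s)>1$ for $1<s<n/2$. Moreover, $\kappa(n,s)\ge2$ in each of the following cases:
\begin{enumerate}[(i)]
\item $s=2$ and $n\ge8$, or $s=m\ge3$ is an integer and $n\ge2m+3$;
\item $\delta>0$, $n\ge n_0(\delta)$, and $1+(\log2+\delta)/\log n\le s\le n/2-1-2/n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the duplication formula,
\begin{equation}\label{eq-logder}
\partial_s\log\kappa=\psi(\tfrac n2+s-1)-\psi(s-\tfrac12)-2\log2,
\end{equation}
which is strictly decreasing in $s$. The first claim follows since $\kappa(n,1)=\kappa(n,n/2)=1$.

(i) We have $\kappa(n,2)=n/4$. For $m\ge3$ and $n\ge2m+3$,
\[
\kappa(n,m)\ge\prod_{j=m}^{2m-2}\Big(1+\frac3{2j}\Big)=\frac{2m-1}m\prod_{j=m}^{2m-2}\Big(1+\frac1{2j+2}\Big)\ge\frac{5m-3}{2m}\ge2.
\]

(ii) By the concavity of $\log\kappa$, it suffices to check the endpoints. At the left one we use $\kappa(n,1+\eps)=n^\eps(1+O(\eps))$. At the right one, we note that $\kappa(n,n/2-1)=2-2/(n-2)$ and that \eqref{eq-logder} equals $-\log2+o(1)$ for $|s-n/2|\le2$. Hence
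\[
\log\big(\tfrac12\kappa(n,\tfrac n2-1-\tfrac2n)\big)=\frac{2\log2-1+o(1)}n>0.\qedhere
\]
\end{proof}

\end{document}
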